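\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Oka}{\operatorname{Oka}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\hull}{\operatorname{hull}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Every open orientable four-manifold is an Oka surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complex structure of any connected noncompact complex surface can be deformed, through complex structures, into one with the Oka property. Consequently, a connected open smooth $4$-manifold carries an Oka structure if and only if it is orientable, and it then carries one in every homotopy class of almost complex structures. No assumption is made on the fundamental group, the ends or the handle decomposition. The result applies to all exotic $\RR^4$'s, to the product of any closed orientable $3$-manifold with a line, and to all punctured closed orientable $4$-manifolds.
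\end{abstract}

\maketitle

\section*{Introduction}

A complex manifold $Y$ is \emph{Oka} if every holomorphic map to $Y$ from a neighborhood of a compact convex set $K\subset\CC^m$ is a uniform limit on $K$ of entire maps $\CC^m\to Y$. By Forstneri\v{c}'s theorem \cite{For06}, these are the targets for which maps from Stein manifolds satisfy the Oka principle with approximation. A basic problem is to decide what this property implies about the topology of $Y$. It goes back to Gromov \cite{Gro89}, who asked whether every finite polyhedron is homotopy equivalent to an elliptic manifold, ellipticity being his sufficient condition for the Oka principle. Ritter \cite{Rit} realized the homotopy types of open Riemann surfaces by elliptic manifolds. Kusakabe's theorem on complements of polynomially convex sets \cite{Kus} and the local characterization of An, Du, Guo, Wang and Xie \cite{ADGWX} have since provided many more Oka manifolds. Recently Guo, Kusakabe and Wang \cite{GKW} showed that every Stein manifold embeds, by a homotopy equivalence, into an Oka open subset of a Euclidean space.

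These realization theorems prescribe a homotopy type. Here we prescribe the \emph{smooth manifold} itself, and we solve the resulting problem for open manifolds of real dimension four. A \emph{surface} is a complex manifold of dimension two, and a disconnected manifold is called Oka when its components are. We call a smooth open embedding $X\to X'$ a \emph{thickening} if it is isotopic, through open embeddings, to a diffeomorphism onto $X'$. A composition of thickenings is a thickening.

The Oka property will be recognized by the following criterion \cite[Theorem 1.3]{ADGWX}. We write $\DD_r$ for the disc of radius $r$ about $0\in\CC$.

\smallskip
\noindent$(\star)$ \emph{A surface $Y$ is Oka if and only if for each $y\in Y$ there are a neighborhood $N$ of $y$, radii $R_\nu\to\infty$ and holomorphic maps $h_{j,\nu}:N\times\DD_{R_\nu}\to Y$, $j=1,2$, with $h_{j,\nu}(\cdot,0)=\mathrm{id}_N$, which converge locally uniformly on some $N\times\DD_{r}$ to maps $h_j(\cdot,\tau)$ such that $\partial_\tau h_1(y,0)$, $\partial_\tau h_2(y,0)$ is a basis of $T_yY$.}
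\smallskip

In particular, the union $\Oka(Y)$ of all Oka open subsets of $Y$ is Oka. Our main theorem is the following.

\begin{THM}\label{thm:A}
Let $Z$ be a connected noncompact complex surface.
\begin{enumerate}[(1)]
\item There exist an open set $X\subset Z$, an Oka surface $Y$ and a holomorphic open embedding $X\to Y$ such that both $X\to Z$ and $X\to Y$ are thickenings.
\item There is a smooth path $(J_s)_{s\in[0,1]}$ of integrable complex structures on $Z$ such that $J_0$ is the given structure and $(Z,J_1)$ is Oka.
\end{enumerate}
\end{THM}

Let us describe the proof. We build $Z$ one handle at a time. From each handle we remove a ball, leaving only a thin shell, and we restore the topology by removing an arc across the shell. Enough points of the shell lie on small holomorphic discs and annuli whose boundary circles are either on the walls of the shell or in the part already constructed. We complete some of these curves by gluing standard ends to the walls, and this produces Oka open sets. The ends must be glued along disjoint sets if the result is to be Hausdorff, so very few curves can be completed. We use families parametrized by a Cantor set, which are thin enough to be made disjoint but have positive capacity. Since $\Oka(Y)$ is locally pseudoconvex, Siciak's cross theorem then spreads the Oka property over the shell. The annuli carry it from the old part of the manifold into the new shell, and they allow us to treat handles of index three like all the others.

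Combining Theorem \ref{thm:A} with the existence theorem for complex structures on open $4$-manifolds gives our second result.

\begin{THM}\label{thm:B}
Let $Z$ be a connected noncompact smooth $4$-manifold without boundary.
\begin{enumerate}[(1)]
\item $Z$ admits an Oka complex structure if and only if it is orientable.
\item Every almost complex structure on $Z$ is homotopic to an Oka complex structure.
\end{enumerate}
\end{THM}

Thus every smoothing of $\RR^4$ is an Oka surface. So is $M\times\RR$ for every connected orientable $3$-manifold $M$, and so is the complement of a point in a closed orientable hyperbolic $4$-manifold.

The neighboring existence problems all have obstructions. The only open Oka curves are $\CC$ and $\CC^*$. The smooth manifold underlying a compact surface of general type has no Oka structure, because every complex structure on it is of general type \cite{FQ}. A Stein surface has a handle decomposition without $3$-handles, and even this is not sufficient in the smooth category, as $S^2\times\RR^2$ shows; see \cite{Gom,GS}.

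Section \ref{sec:local} collects the local statements on Oka sets, pseudoconvex sets and real hypersurfaces. In Section \ref{sec:gluing} we select the curves to be completed and glue in their ends. The shells are constructed in Section \ref{sec:proofA}, where Theorem \ref{thm:A} is proved. Section \ref{sec:smooth} deduces Theorem \ref{thm:B}.

\section{Local constructions}\label{sec:local}

Put $\DD=\DD_1$ and $\DD^*=\DD\setminus\{0\}$. We begin with the standard pieces of the gluing. Let $A$ be one of $\CC$, $\CC^*$, $\DD$, $\DD^*$. Set $g(t)=t$ if $0\in A$, and $g(t)=1/t$ otherwise. For $R\geq1$ define
$$\lambda(t)=\max\{1,|g(t)|/R\},\qquad G(A,R)=\{(z,t)\in\CC\times A:\ |z|<\lambda(t)\}.$$
Propagation from the boundary of a disc to its interior is an idea of \cite{OAI}, also used in \cite{ADGWX}. We need the following variant, which includes annuli.

\begin{lemma}\label{lem:model}
Let $\varphi:G(A,R)\to Y$ be a holomorphic open embedding into a surface. If $A$ is $\DD$ or $\DD^*$, assume that there is $r_0<1$ such that $\varphi(z,t)\in\Oka(Y)$ whenever $|t|>r_0$. Then the image of $\varphi$ is contained in $\Oka(Y)$.
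\end{lemma}

\begin{proof}
Let $Y'$ be the union of $\Oka(Y)$ and the image of $\varphi$. It suffices to verify the condition in $(\star)$ for $Y'$ at a point $y=\varphi(z_0,t_0)$.

Set $p_1(t)=z_0$ if $|g(t_0)|\leq R$, and $p_1(t)=z_0g(t)/g(t_0)$ otherwise. Then $|p_1|\leq\theta\lambda$, where $\theta=|z_0|/\lambda(t_0)<1$. Set $p_2=p_1+b\,(g-g(t_0))$. Since $1\leq\lambda$ and $|g|\leq R\lambda$, for small $b\neq0$ and $\varepsilon>0$ the formulas
$$f_j(z,t)=\varphi(p_j(t)+z,\,t),\qquad j=1,2,$$
define open embeddings of $\DD_{2\varepsilon}\times A$. Both send $(0,t_0)$ to $y$, and their $t$-derivatives at this point are independent. Write $t*\tau=t+\tau$ if $0\in A$, and $t*\tau=te^\tau$ otherwise. Define $h_j$ by
\begin{equation}\label{eq:h}
h_j(f_j(z,t),\tau)=f_j(z,t*\tau).
\end{equation}
If $A$ is $\CC$ or $\CC^*$, then $h_j$ is entire in $\tau$ and we are done.

Otherwise fix $\max\{r_0,|t_0|\}<r_1<r_2<1$. For large $\nu$ let $A_\nu=\DD_\nu$ if $A=\DD$, and $A_\nu=\{1/\nu<|t|<\nu\}$ if $A=\DD^*$. Cover $A_\nu$ by $A'=A_\nu\cap\DD_{r_2}$ and $A''=\{r_1<|t|<\nu\}$. For small $\rho>0$, the map
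$$F'(z,t,v)=\varphi(p_j(t)+z+v_1,\ t+v_2)$$
is holomorphic near the closure of $\DD_\varepsilon\times A'\times\DD_\rho^2$ and is an embedding in $v$. It sends the closure of $\DD_\varepsilon\times(A'\cap A'')\times\DD_\rho^2$ into $\Oka(Y)$. This compact set is holomorphically convex in $\CC\times\CC^*\times\CC^2$ and is a retract of it. By the Oka principle with approximation \cite{For06}, $F'$ is a uniform limit on this set of holomorphic maps $F'':\CC\times\CC^*\times\CC^2\to\Oka(Y)$.

For $t\in A'\cap A''$ and $v\in\DD^2_{\rho/2}$ we can write $F''(z,t,v)=F'(z,t,v+c(z,t,v))$, with $c$ holomorphic and as small as we wish. In this situation the gluing lemma for sprays \cite[Lemma 2.5]{ADGWX} gives holomorphic maps $a'$ on $\DD_\varepsilon\times A'$ and $a''$ on $\DD_\varepsilon\times A''$, which tend uniformly to zero with $c$, such that
$$F'(z,t,a'(z,t))=F''(z,t,a''(z,t))\qquad\text{for }t\in A'\cap A''.$$
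The two sides define a holomorphic map $f_{j,\nu}:\DD_\varepsilon\times A_\nu\to Y'$. If we require $|a'|<1/\nu$, then $f_{j,\nu}\to f_j$ near $(0,t_0)$. Hence the maps $f_{j,\nu}$ have local inverses on a fixed neighborhood of $y$. Formula \eqref{eq:h}, with $f_{j,\nu}$ in place of $f_j$, defines the required maps $h_{j,\nu}$.
\end{proof}

An open subset $O$ of a surface $Y$ is \emph{locally pseudoconvex} if its intersection with each coordinate bidisc in $Y$ is pseudoconvex. Lemma \ref{lem:model}, applied to $G(\DD,1)=\DD^2$, shows that $\Oka(Y)$ contains every embedded bidisc whose Hartogs figure it contains. By the Hartogs characterization of pseudoconvexity,
\begin{equation}\label{eq:pc}
\Oka(Y)\text{ is locally pseudoconvex in }Y.
\end{equation}
The interior of an intersection of locally pseudoconvex open sets is locally pseudoconvex. Every open set $T\subset Y$ therefore lies in a smallest such set, denoted by $\hull_Y(T)$. The next two lemmas give points of this hull.

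\begin{lemma}\label{lem:hartogs}
Let $O\subset Y$ be locally pseudoconvex.
\begin{enumerate}[(1)]
\item Let $u$ be a smooth function near $q\in Y$, with $du(q)\neq0$, whose Levi form is positive on the complex tangent line of $\{u=u(q)\}$ at $q$. If $O$ contains $\{u>u(q)\}$ near $q$, then $q\in O$.
\item Let $\varphi:N\to Y$ be a holomorphic open embedding, $N\subset\CC^2$, and let $U\subset\CC$ be an open disc with $\varphi(N\cap(U\times\CC))\subset O$. Let $z_0\in\partial U$, and let $S\subset\CC$ be a connected open set with $\{z_0\}\times S\subset N$. If $\varphi(\{z_0\}\times S)$ meets $O$, then it is contained in $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the classical theorem of E.~E.~Levi. For (2), we show that $\{t\in S:\varphi(z_0,t)\in O\}$ is closed in $S$. Let $t_*\in S$ be in its closure. Choose $s>0$ such that the bidisc of radius $2s$ about $(z_0,t_*)$ lies in $N$, and choose $t_1$ with $|t_1-t_*|<s$ and $\varphi(z_0,t_1)\in O$. For $z$ near $z_0$, let $r(z)\leq s$ be the largest radius such that $\varphi(z,t)\in O$ for $|t-t_1|<r(z)$. By pseudoconvexity, $-\log r$ is subharmonic. We have $r=s$ on $U$, and a disc is not thin at its boundary points. Hence $r(z_0)=s$, and $\varphi(z_0,t_*)\in O$.
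\end{proof}

From now on $E\subset[0,1/2]$ is the Cantor set obtained by repeatedly keeping the first and last fifths of each interval. It contains $0$, and its box dimension is $\log2/\log5<1/2$. Being uniformly perfect, it is locally regular in the sense of potential theory.

\begin{lemma}\label{lem:cross}
There is $\eta\in(0,1/2)$ such that every pseudoconvex open set $O\subset\DD^2$ which contains $(E\times\DD)\cup(\DD\times E)$ also contains the bidisc of radius $\eta$ about each point of $E\times E$.
\end{lemma}

\begin{proof}
Siciak's cross theorem (\cite{Sic}, see also \cite{JP}) states that every separately holomorphic function on this cross extends holomorphically to its open neighborhood $\{\omega(z)+\omega(z')<1\}$. Here $\omega:\DD\to[0,1)$ is the relative extremal function of $E$, which vanishes on $E$. Choose $\eta$ so that this neighborhood contains the bidiscs in the statement.

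A function $f\in\mathcal O(O)$ agrees near each point of $E\times E$ with the extension of its restriction to the cross, because $E$ has no isolated points. So the Taylor series of $f$ at such a point converges on the bidisc of radius $\eta$. Since the components of $O$ are domains of holomorphy, this bidisc lies in $O$.
\end{proof}

We turn to smooth real hypersurfaces of a surface $Z$. A cooriented hypersurface $M=\{\sigma=0\}$ is \emph{strictly pseudoconvex} at $q$ if the Levi form of $\sigma$ is positive on the complex tangent line at $q$. Our curves will come from the following two lemmas.

\begin{lemma}\label{lem:twopoints}
Let $M=\{\sigma=0\}$ be strictly pseudoconvex at $q$, and let $F\subset M$ be a smooth two-dimensional real submanifold through $q$. Every neighborhood of $q$ contains an embedded closed holomorphic disc with the following properties.
\begin{enumerate}[(1)]
\item It meets $M$ transversely along one circle $\gamma\ni q$ in its interior, with $\sigma<0$ inside $\gamma$ and $\sigma>0$ outside $\gamma$.
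\item The circle $\gamma$ meets $F$ in exactly two points, transversely in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose coordinates centered at $q$ in which $M$ is given by
$$\Im w=|z|^2+O(|z|^3+|z||u|+u^2),\qquad u=\Re w.$$
Under the dilations $(z,w)\mapsto(z/r,w/r^2)$, $r\to0$, the hypersurface converges smoothly on compact sets to $M_0=\{\Im w=|z|^2\}$. Use $(z,u)$ as coordinates on $M_0$. If $T_qF$ is not complex, then $F$ converges to $F_0=\{\Re(cz)=0\}$ for some $c\neq0$. If $T_qF$ is complex, then, after a rotation of $z$, it converges to
$$F_0=\{u=\mu|z|^2+\nu\Re z^2\},\qquad\mu\in\RR,\quad\nu\geq0.$$
Both conclusions are stable under small perturbations, so it suffices to treat $(M_0,F_0)$ by a disc through the origin.

For $a=e^{i\alpha}$ take the disc $\{w=2i\bar az,\ |z-a|\leq2\}$. On it $|z|^2-\Im w=|z-a|^2-1$. Thus (1) holds, and $\gamma$ is given by
$$z=a(1+e^{i\theta}),\qquad u=-2\sin\theta.$$
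In the first case, (2) holds whenever the line $\Re(cz)=0$ is not tangent to the circle $|z-a|=1$. In the second case, along $\gamma$ we have
$$\mu|z|^2+\nu\Re z^2-u=4\cos\tfrac\theta2\,\Big(\cos\tfrac\theta2\,\big(\mu+\nu\cos(\theta+2\alpha)\big)+\sin\tfrac\theta2\Big).$$
This function has a simple zero at $\theta=\pi$. With $x=\tan(\theta/2)$, its other zeros are the real roots of
$$P(x)=x^3+(\mu-\nu\cos2\alpha)x^2+(1-2\nu\sin2\alpha)x+\mu+\nu\cos2\alpha.$$
If $|\mu|<\nu$, take $\cos2\alpha=\mu/\nu$ and $\sin2\alpha<0$. Then $P'>0$ on $\RR$. If $|\mu|\geq\nu$, take $\cos2\alpha=\pm1$ with $\mu\cos2\alpha=|\mu|$. After replacing $P(x)$ by $-P(-x)$ if necessary, we get $P(x)=(x^2+1)(x+m)+2\nu$, where $m=|\mu|-\nu\geq0$. Its real roots lie in $(-\infty,-m]$, where $P'(x)=x(3x+2m)+1>0$. In both situations $P$ has exactly one real root, and it is simple.
\end{proof}

\begin{lemma}\label{lem:annuli}
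Let $Q$ be a smooth closed $3$-ball in a hypersurface $M\subset Z$. After an arbitrarily $C^\infty$-small ambient isotopy supported near $Q$, the following holds. For each $q\in\Int Q$ there is a holomorphic open embedding $\varphi$ of a neighborhood of $\{0\}\times\partial\DD\subset\CC^2$ into $Z$ such that
$$q\in\varphi(\{0\}\times\partial\DD)\subset\Int Q$$
and $\varphi(0,\cdot)$ is transverse to $M$ along $\partial\DD$.
\end{lemma}

\begin{proof}
The existence of a smooth complex curve with contact of order at least five with $M$ at a point imposes six real conditions on the $4$-jet of $M$. Indeed, the coefficients of $z^a\bar z^b$ with $a,b\geq1$ and $a+b\leq4$ must vanish in a normalized graphing function. By jet transversality we may assume that there is no such point in $Q$. Equivalently, $M$ has type at most four there. In particular its field $\xi$ of complex tangent lines is bracket generating \cite{Koh}. This condition is open, so we may also assume that $M$ is real analytic near $Q$.

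Choose a vector field $v$ on $\Int Q$ transverse to $\xi$, and call a path positive if it crosses $\xi$ in the same direction as $v$. The endpoints of nonconstant piecewise smooth positive paths in $\Int Q$ starting at $q$ form a nonempty open set $\mathcal A$. Suppose that $x\in\mathcal A$ and $x'=\exp(w)(x)$, where $w$ is a vector field tangent to $\xi$. For small $\varepsilon>0$ the point $\exp(-w-\varepsilon v)(x')$ is in $\mathcal A$. It is joined to $x'$ by a positive path, so $x'\in\mathcal A$. Chow's connectivity theorem now gives $\mathcal A=\Int Q$.

Hence there is a positive loop through $q$. By smoothing, general position and approximation, we make it an embedded real analytic circle through $q$ transverse to $\xi$. Its complexification is an embedded annulus transverse to $M$. This annulus is Stein and has trivial normal bundle, so it has a holomorphic product neighborhood near the circle \cite{Siu}.
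\end{proof}

The last local statement is a standard convexification.

\begin{lemma}\label{lem:convexify}
Let $P$ be a compact submanifold of dimension at most two, possibly with boundary, in a cooriented hypersurface $M\subset Z$. Assume that $M$ is strictly pseudoconvex along $\partial P$. After an ambient isotopy with compact support in any given open set containing $P\setminus\partial P$, the hypersurface is strictly pseudoconvex along $P$.
\end{lemma}

\begin{proof}
Call a point of $P$ bad if $M$ is not strictly pseudoconvex there. Choose a compact neighborhood $P_1\subset P\setminus\partial P$ of the bad points.

If $\dim P=2$, a small isotopy ensures that $P_1$ contains finitely many complex points, and that at each of them $P=\{w=\psi(z)\}$ with $\psi=O(|z|^2)$ and $\psi_{z\bar z}(0)\neq0$. At such a point $d\sigma=\Re(c\,dw)$. Differentiating $\sigma(z,\psi(z))=0$ gives
$$\sigma_{z\bar z}(0)=-\Re\big(c\,\psi_{z\bar z}(0)\big).$$
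A rotation of the normal coordinate $w-\psi(z)$, cut off near the point, fixes $P$ and changes $\arg c$ arbitrarily. We may thus assume that no bad point is complex.

In all dimensions $P$ is now totally real near its compact set of bad points. The square $d^2$ of the distance to $P$ is strictly plurisubharmonic there. Replace $\sigma$ by $\sigma+s\chi d^2$, where $\chi\geq0$ is a cutoff supported in this region and positive on the bad set. Along $P$ the $1$-jet does not change, and the Levi form increases by $s\chi$ times that of $d^2$. For large $s$ no bad point remains. As $s$ varies we obtain an isotopy of germs of hypersurfaces along $P$, constant off the support of $\chi$. It extends to the required ambient isotopy.
\end{proof}

\section{Construction of the surfaces}\label{sec:gluing}

We now enlarge a domain by gluing copies of the sets $G(A,R)$ along families of curves. Gluings along families of discs and annuli are used for other purposes in \cite{FR,KZ}. Here the main task is to choose enough families with disjoint boundaries.

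Let $W\subset Z$ be a compact smoothly bounded domain, not necessarily connected. Let $B\subset\partial W$ and $V\subset\Int W$ be open subsets.

\begin{definition}\label{def:adm}
A curve $\varphi(\{0\}\times S)$ is \emph{admissible} for $(W,B,V)$ if $S\subset\CC$ is a compact smoothly bounded domain, $\varphi$ is a holomorphic open embedding of a neighborhood of $\{0\}\times S$ into $Z$ with $\varphi(\{0\}\times\Int S)\subset\Int W$, and one of the following holds:
\begin{enumerate}[(i)]
\item $S$ is a topological disc, and we put $A=\CC$;
\item $S$ is an annulus separating $0$ from $\infty$, and we put $A=\CC^*$;
\item $S$ is such an annulus, its outer boundary is $\partial\DD$, and $\varphi(\{0\}\times\partial\DD)\subset V$; we put $A=\DD^*$.
\end{enumerate}
Moreover, every boundary circle, except the outer one in (iii), is required to lie in $B$, and the curve must be transverse to $\partial W$ along it. The union of these circles in $B$ is the \emph{rim} of the curve.
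\end{definition}

By transversality, for small $z$ there is a domain $S_z$, depending smoothly on $z$, such that $\varphi(\{z\}\times S_z)$ is admissible of the same type. We call these curves the \emph{slices} of $\varphi$. The slices over an open set of parameters cover a relatively open subset of $W\setminus V$. For an open disc $U$ whose closure consists of such parameters, the open set
$$T=\varphi\big(\{(z,t):z\in U,\ t\in\Int S_z\}\big)$$
is a \emph{tube}. Its \emph{mouth} is the union of the rims of its slices, an open subset of $B$.

An admissible curve can also be tilted about any of its points $y=\varphi(0,t_0)$. For small $b\in\CC$, the chart
\begin{equation}\label{eq:tilt}
\varphi_b(z,t)=\varphi(z+b(t-t_0),\,t)
\end{equation}
defines an admissible curve through $y$. If $\Sigma\not\ni y$ is a compact set of Hausdorff dimension less than two, this curve misses $\Sigma$ for almost every small $b$. Indeed, the exceptional values of $b$ lie in the image of $\varphi^{-1}(\Sigma)\cap\{t\neq t_0\}$ under the locally Lipschitz map $z/(t-t_0)$.

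\begin{prop}\label{prop:tubes}
Let $C\subset W\setminus V$ be a compact set each point of which lies on an admissible curve. Let $\Lambda\subset W$ be a finite union of compact smooth arcs, and put $X=\Int W\setminus\Lambda$. There is an at most countable family of tubes $T_i\subset X$, with pairwise disjoint mouths, such that
$$C\cap X\subset\hull_X\Big(\bigcup_iT_i\Big).$$
\end{prop}

\begin{proof}
Consider a finite family $\TT$ of tubes whose closures miss $\Lambda$ and whose mouths have pairwise disjoint closures. Write $\hull(\TT)$ for the hull of their union in $X$. Call an admissible curve \emph{free} if its rim misses the closures of these mouths. We shall maintain two properties:
\begin{enumerate}[(I)]
\item each point of $C$ lies on a free curve or in the closure of a tube of $\TT$;
\item $\overline T\cap X\subset\hull(\TT)$ for every $T\in\TT$.
\end{enumerate}
They hold for the empty family. Given $\TT$ and a compact set $L\subset C\cap X$, we shall enlarge $\TT$, preserving (I) and (II), so that its hull contains $L$. The proposition follows by exhausting $C\cap X$.

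\medskip\noindent{\it Step 1: crosses.}
Let $y$ belong to the compact set $L\setminus\hull(\TT)$. By (I) and (II), it is an interior point $\varphi(0,t_0)$ of a free curve. After tilting, this curve misses $\Lambda$. Take a second chart $\varphi_b$, with $b\neq0$ small. The slice parameters $z$ and $z'=z-b(t-t_0)$ of the two charts are coordinates centered at $y$.

Choose $s>0$ so small that all slices of either chart with parameter in $\overline\DD_{2s}$ are free and miss $\Lambda$, and that the bidisc $\{|z|,|z'|<2s\}$ is covered by the interiors of the slices of each chart. Let $|a|,|a'|<\eta s/2$. Suppose that a locally pseudoconvex open subset of $X$ contains the interiors of the slices of $\varphi$ over $a+sE$ and those of $\varphi_b$ over $a'+sE$. By Lemma \ref{lem:cross}, it contains
\begin{equation}\label{eq:crosshull}
\{\operatorname{dist}(z,a+sE)<\eta s,\quad\operatorname{dist}(z',a'+sE)<\eta s\}.
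\end{equation}
In particular it contains the bidisc of radius $\eta s/2$ about $y$, which does not depend on $a,a'$.

Finitely many of these last bidiscs cover $L\setminus\hull(\TT)$. List the corresponding charts, two for each bidisc, as $\varphi^1,\dots,\varphi^m$. Their parameter sets are $E_i=a_i+s_iE$, where the $a_i$ are still to be chosen.

\medskip\noindent{\it Step 2: disjoint rims.}
Let $\Sigma_i$ be the union of the rims of the slices of $\varphi^i$ over $E_i$. It is compact, with upper box dimension at most $1+\dim E$. If $\Sigma_i$ meets $\Sigma_l$, then $a_i=z-s_ie$ for some $e\in E$ and some point $\varphi^i(z,t)\in\Sigma_l$. For fixed $\Sigma_l$, these values form a set of Hausdorff dimension at most $1+2\dim E<2$. We can therefore choose $a_1,\dots,a_m$ successively so that the $\Sigma_i$ are pairwise disjoint.

Choose open neighborhoods $P_i$ of $E_i$, relatively compact in its $\eta s_i$-neighborhood, such that the compact sets $\Sigma_i^+$ swept out by the rims over $\overline P_i$ are still pairwise disjoint. They miss the closures of the old mouths.

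\medskip\noindent{\it Step 3: the width of the new tubes.}
Enlarge slightly the parameter disc of each tube of $\TT$. If the enlargement is small, every added slice outside the closure of that tube is free, and its rim misses all the $\Sigma_i^+$. Remove from $C$ the slices over these enlarged discs and the slices over the $P_i$. What remains is a compact set $C'$, disjoint from $\Sigma=\bigcup\Sigma_i$.

By (I) and tilting, each point of $C'$ lies on a free curve which misses $\Sigma$. Nearby slices of that curve are free, stay away from $\Sigma$, and cover a neighborhood of the point in $C'$. By compactness, there is one neighborhood $N$ of $\Sigma$ such that each point of $C'$ lies on a free curve missing $N$.

Cover each $E_i$ by finitely many open discs with disjoint closures in $P_i$, so small that the closures of the corresponding mouths lie in $N$. Add the tubes over these discs to $\TT$. The closures of all mouths are pairwise disjoint, and by Step 1 the new hull contains $L$.

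Property (I) holds on $C'$ by the choice of $N$. It holds on the removed slices because each of them is either free for the new family or contained in the closure of a tube. For (II), the interior of every slice in the closure of a new tube meets the corresponding set \eqref{eq:crosshull}, and hence meets the hull. Lemma \ref{lem:hartogs}(2) shows that it is contained in the hull.
\end{proof}

We can now perform the gluing. Let $X\subset Z$ be open, and let $T_i\subset X$ be countably many tubes, possibly associated with different triples $(W,B,V)$. Assume that \emph{their mouths are pairwise disjoint and disjoint from $X$}. Normalize the parameter disc of each $T_i$ to be $\DD$, and write $T_i=\varphi_i(\Gamma_i)$, where
$$\Gamma_i=\{(z,t):z\in\DD,\ t\in\Int S_z\}.$$
Let $A_i$ be given by Definition \ref{def:adm}. Choose $R_i$ so large that $\lambda=1$ on a neighborhood of all the $S_z$, $z\in\overline\DD$. Then $\Gamma_i$ is an open subset of $G_i=G(A_i,R_i)$, and $\varphi_i$ maps its frontier in $G_i$ onto the mouth of $T_i$. Define
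\begin{equation}\label{eq:Y}
Y=\Big(X\sqcup\bigsqcup_iG_i\Big)\Big/\big(x\sim\varphi_i(x),\ x\in\Gamma_i\big).
\end{equation}

\begin{prop}\label{prop:glue}
The space $Y$ is a complex surface, and $X\to Y$ is a thickening.
\end{prop}

\begin{proof}
The quotient map is open and the identifications are holomorphic. To see that $Y$ is Hausdorff, we check that the equivalence relation is closed. Suppose that $x_n\in\Gamma_i$ converges to $x\in G_i\setminus\Gamma_i$. Then $\varphi_i(x_n)$ converges in $Z$ to a point of the mouth of $T_i$, so it has no limit in $X$. Nor can its representatives in another $G_l$ converge there, since the same point of $Z$ would then belong to $T_l\subset X$ or to the mouth of $T_l$. Thus $Y$ is a complex surface.

Each $G_i$ is open in $Y$ and meets $X$ exactly in $\Gamma_i$. Hence the closure of $X$ in $Y$ is a smooth manifold whose boundary is the disjoint union of the mouths. For every $z$, the components of $A_i\setminus\Int S_z$ are closed discs with one interior point removed. After rescaling the $z$-discs, $G_i\setminus\Gamma_i$ is therefore the product of the mouth with $[0,\infty)$. So $Y$ is obtained from $\overline X$ by attaching an open collar to its boundary. The collar neighborhood theorem gives the last assertion.
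\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

The boundary of a compact smooth domain $D\subset Z$ will be cooriented by a defining function which is \emph{positive inside} $D$. We say that $D$ is \emph{concave} at a boundary point if $\partial D$ is strictly pseudoconvex there for this coorientation. A \emph{marked domain} is a pair $(D,Q)$, where $Q\subset\partial D$ is a finite disjoint union of smooth closed $3$-balls and $D$ is concave along $\partial D\setminus\Int Q$. We allow $D$ to be empty or disconnected.

The following proposition is the inductive step. The compact set $K$ stands for the balls and arcs removed at earlier stages.

\begin{prop}\label{prop:handle}
Let $(D,Q)$ be a marked domain and $K\subset\Int D\cup Q$ a compact set. Let $D^0\subset Z$ be obtained from $D$ by attaching a handle of index $p\leq3$ away from $Q$ and smoothing the corners. Then there exist a marked domain $(D',Q')$, a smooth closed $4$-ball $H\subset\Int D'\setminus\Int D$, a smooth arc $\Lambda\subset D'\setminus D$ and a compact set $C\subset D'\setminus(\Int D\cup\Int H)$ with the following properties.
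\begin{enumerate}[(1)]
\item $D\subset D'$, $Q\subset Q'$, and $D'=D$ near $Q$. The domains $D^0$ and $D'$ are ambient isotopic relative to any given compact subset of $\Int D$.
\item The arc $\Lambda$ joins $\partial H$ to $\Int(Q'\setminus Q)$, is transverse to both, and has interior in $\Int D'\setminus H$.
\item Put $B=\partial H\cup\Int(Q'\setminus Q)$ and $V=\Int D\setminus K$. Each point of $C$ lies on a curve which misses $K$ and is admissible for $(D'\setminus\Int H,B,V)$.
\item Put $X=\Int D'\setminus(K\cup H\cup\Lambda)$. The only locally pseudoconvex open subset of $X$ containing $V\cup(C\cap X)$ is $X$.
\end{enumerate}
\end{prop}

\begin{proof}
\noindent{\it Step 1: the new boundary.}
Let $M=\partial D^0$. Its new part is
$$M_0=\overline{M\setminus D}\simeq\mathbb B^p\times S^{3-p},$$
where $\mathbb B^p$ is the closed $p$-ball. The domain $D^0$ is concave outside $\Int M_0\cup\Int Q$. If $p\leq2$, Lemma \ref{lem:convexify} makes it concave along $\mathbb B^p\times\{\mathrm{pt}\}$ as well, by an isotopy supported off $D$. The complement of this submanifold in $\Int M_0$ is an open $3$-ball. If $p=3$, then $\Int M_0$ itself consists of two open $3$-balls.

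We can thus choose $P\subset\Int P'$ and $P'\subset\Int M_0$, each a closed ball (a pair of balls if $p=3$), so that $D^0$ is concave outside $\Int P\cup\Int Q$. After a further small isotopy off $D$, the conclusion of Lemma \ref{lem:annuli} holds on $\Int P'$.

Enlarge $M_0$ by a small closed collar in $M$ to a set $M_1=\{\beta\leq0\}$ disjoint from $Q$. Here $\beta$ is a smooth function on $M$ with $0$ as a regular value. Put $F=\{\beta=0\}$, which is empty if $p=0$. Note that $D=D^0$ near $F$. Identify a tubular neighborhood of $M$ with $M\times(-1,1)$, with second coordinate $\sigma$ positive inside $D^0$. Functions on $M$ are extended independently of $\sigma$.

Take a smooth function $\chi:M\to[0,1]$ equal to $1$ near $M_1$ and with support disjoint from $Q$. For small $\delta>0$ set
$$u=\sigma+\delta\chi,\qquad D'=D^0\cup\{-\delta\chi\leq\sigma\leq0\},\qquad Q'=Q\cup(P'\times\{-\delta\}).$$
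We fix $\delta$ so small that the following hold.
\begin{enumerate}[(a)]
\item The level sets of $u$ are strictly pseudoconvex at all points of $(\operatorname{supp}\chi\setminus\Int P)\times[-\delta,0]$.
\item For every $\kappa\in(0,\delta)$, each point of $P\times[-\delta,-\kappa]$ lies on a closed holomorphic annulus in $\Int P'\times[-\delta,-\kappa]$, transverse to the levels of $\sigma$, with one boundary circle on each of the two extreme levels.
\end{enumerate}
Condition (a) holds by compactness. For (b), the slices $z=\mathrm{const}$ of finitely many charts from Lemma \ref{lem:annuli} cover a neighborhood of $P$ in $Z$. On these slices, for $z$ small and $|t|$ near $1$, the radial derivative of $\sigma$ does not vanish. Their intersections with $\{-\delta\leq\sigma\leq-\kappa\}$ are the required annuli.

By (a), the pair $(D',Q')$ is a marked domain. It satisfies (1).

\medskip\noindent{\it Step 2: the ball and the arc.}
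At each point of $F$ take a disc as in Lemma \ref{lem:twopoints}. Choose it so small that it misses $K$ and lies in the region where $\sigma>-\delta$, $\chi=1$ and $D=D^0$. The nearby slices of a product chart have the same properties. Finitely many compact families of these discs cover a neighborhood of $F$ in $Z$. We fix these families before choosing the last parameter $\kappa$.

For small $\kappa\in(0,\delta)$ consider
$$\overline{D^0\setminus D}\ \cup\ \big(M_1\times[-\kappa,0]\big).$$
This is the handle together with a thin flange along $\partial D$. Its only corners are $F\times\{0\}$ and $F\times\{-\kappa\}$. Round them off in the coordinates $(\beta,\sigma)$, within $\{-\kappa\leq\beta\leq0\}$. The result is a smooth closed $4$-ball $H$.

We take $\kappa$ so small that $P'\subset\{\beta<-\kappa\}$, that our discs cover $\{|\beta|\leq\kappa,\ |\sigma|\leq\kappa\}$, and that the following holds.
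\begin{enumerate}[(c)]
\item Each of these discs is transverse to $\partial H$ and meets $H$ in one closed topological disc contained in its interior.
\end{enumerate}
Indeed, the circle $\gamma$ of such a disc meets $M_1$ in a single arc. The function $\sigma$ has no critical point on the disc near $\gamma$, and $(\beta,\sigma)$ are coordinates on the disc near the two ends of the arc. The intersection with $H$ is therefore a thin strip along this arc with rounded ends.

Finally, put $\Lambda=\{q_0\}\times[-\delta,-\kappa]$ for some $q_0\in\Int P$. This gives (2).

\medskip\noindent{\it Step 3: the admissible curves.}
The shell is the set
$$\mathcal R=\{-\delta\chi<\sigma\leq0\}\setminus H,$$
and $X=V\cup(\mathcal R\setminus\Lambda)$. We claim that each point $y$ of the compact set
$$C_0=\big(\overline{\mathcal R}\cap\partial H\big)\cup\big(P\times[-\delta,-\kappa]\big)$$
lies on an admissible curve missing $K$.

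If $y\in P\times[-\delta,-\kappa]$, condition (b) provides a curve of type (ii).

If $y\in\partial H$ and $|\beta(y)|\leq\kappa$, take one of the discs of Step 2 through $y$ and remove its intersection with $\Int H$. By (c), what remains is an annulus whose inner boundary is on $\partial H$. Its outer boundary lies in $\{\sigma>0\}$, hence in $V$. Parametrize the disc by $\overline\DD$ so that $0$ is sent into $\Int H$. The annulus is then a curve of type (iii).

In the remaining case $\sigma(y)=-\kappa$, $\beta(y)<-\kappa$, and $y$ does not lie over $P$. Near $y$ the domain $D'\setminus\Int H$ is $\{\sigma\leq-\kappa\}$. By (a) we can apply Lemma \ref{lem:twopoints}(1) to this level of $\sigma$. The part of the resulting disc bounded by $\gamma$ is a curve of type (i).

This proves the claim. Nearby slices cover nearby points, so (3) holds for a sufficiently small compact neighborhood $C$ of $C_0$ in $\overline{\mathcal R}$.

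\medskip\noindent{\it Step 4: the rest of the shell.}
Let $O\subset X$ be locally pseudoconvex and contain $V\cup(C\cap X)$. Suppose that $X\setminus O$ is nonempty. It is contained in $\mathcal R$, where $u>0$. Let $q$ be a maximum point of $u$ on its compact closure in $\overline{\mathcal R}$.

Then $u(q)>0$, and $q\notin C_0$ because $C$ is a neighborhood of $C_0$. Since $\Lambda\subset C_0$, it follows that $q\in\mathcal R\setminus\Lambda\subset X$. Thus $q\in X\setminus O$. Moreover $q$ lies over $\operatorname{supp}\chi\setminus P$, so the level set of $u$ is strictly pseudoconvex at $q$ by (a). By maximality, $O$ contains $\{u>u(q)\}$ near $q$. Lemma \ref{lem:hartogs}(1) gives $q\in O$, a contradiction. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Since $Z$ is connected and noncompact, it has a Morse exhaustion without critical points of index four \cite{Phi}. Hence $Z=\bigcup N_k$, where $N_0=\varnothing$, $N_{k-1}\subset\Int N_k$, and the compact domain $N_k$ is obtained from $N_{k-1}$ by adding a collar and one handle of index at most three. If there are finitely many handles, we insert cancelling pairs of indices $0$ and $1$ to make the sequence infinite. Fix a Riemannian metric on $Z$.

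\medskip\noindent{\it Step 1: the marked domains.}
We construct marked domains $(D_k,Q_k)$, sets $H_k,\Lambda_k,C_k,B_k$ as in Proposition \ref{prop:handle}, and diffeomorphisms $\psi_k$ of $Z$, such that:
\begin{itemize}
\item $D_k$ is obtained from $L_k=\psi_k(N_k)$ by adding a collar;
\item $\psi_k$ is isotopic to $\psi_{k-1}$ relative to $N_{k-1}$;
\item for $j\leq k$, the set $L_k$ contains all points of $D_j$ at distance at least $1/k$ from $\partial D_j$.
\end{itemize}
Start with $D_0=\varnothing$ and $\psi_0=\mathrm{id}$. Suppose that stage $k-1$ is complete. By uniqueness of collars, an isotopy fixed on $L_{k-1}$ turns $\psi_{k-1}(N_k)$ into $D_{k-1}$ with one handle attached. The attaching sphere has dimension at most two. By general position it misses the centers of the balls of $Q_{k-1}$, so a further isotopy moves the attaching region off these balls.

Apply Proposition \ref{prop:handle} with $K=\bigcup_{j<k}(H_j\cup\Lambda_j)$ to obtain the data at stage $k$. By part (1) of that proposition, another isotopy fixed on $L_{k-1}$ carries the handlebody onto the complement in $D_k$ of an arbitrarily thin collar. This defines $\psi_k$.

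The $\psi_k$ stabilize on compact sets to a diffeomorphism from $Z$ onto
$$\Omega=\bigcup_kL_k=\bigcup_k\Int D_k.$$
Concatenating the isotopies joins it to the identity through open embeddings of $Z$ into itself. Hence $\Omega\to Z$ is a thickening.

\medskip\noindent{\it Step 2: the open set $X$.}
Set
$$W_k=D_k\setminus\bigcup_{j\leq k}\Int H_j,\qquad X_k=\Int W_k\setminus\bigcup_{j\leq k}\Lambda_j,\qquad X=\bigcup_kX_k.$$
Since $H_k\cup\Lambda_k$ misses $\Int D_{k-1}$, the $X_k$ increase and $X=\Omega\setminus\bigcup_k(H_k\cup\Lambda_k)$.

The balls $Q_k$ remain in the boundary of all later domains, so they miss $\Omega$. Thus each $(H_k\cup\Lambda_k)\cap\Omega$ is a smooth closed ball with a properly embedded smooth ray attached. These sets are pairwise disjoint and locally finite in $\Omega$. Each has a regular neighborhood of the form $\mathbb B^3\times[0,\infty)$, and we may take these neighborhoods disjoint and locally finite. In each neighborhood, push the ball along its ray to infinity. This shows that $X\to\Omega$ is a thickening, and therefore so is $X\to Z$.

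\medskip\noindent{\it Step 3: the gluing.}
By Proposition \ref{prop:handle}(3), each point of $C_k$ lies on a curve admissible for $(W_k,B_k,X_{k-1})$. Proposition \ref{prop:tubes} gives tubes $T_{k,i}\subset X_k$, with pairwise disjoint mouths in $B_k$, such that
\begin{equation}\label{eq:stage}
C_k\cap X_k\subset\hull_{X_k}\Big(\bigcup_iT_{k,i}\Big).
\end{equation}
The sets $B_k=\partial H_k\cup\Int(Q_k\setminus Q_{k-1})$ are pairwise disjoint and disjoint from $X$. We can therefore use the tubes of all stages simultaneously in \eqref{eq:Y}. By Proposition \ref{prop:glue}, we obtain a surface
$$Y=X\cup\bigcup_{k,i}G_{k,i}$$
for which the holomorphic embedding $X\to Y$ is a thickening.

\medskip\noindent{\it Step 4: the Oka property.}
We prove by induction that $X_k$ and all the $G_{k,i}$ lie in $\Oka(Y)$. We have $X_0=\varnothing$. Assume that $X_{k-1}\subset\Oka(Y)$.

For a tube of type (iii) at stage $k$, the outer circles of the slices over its closed parameter disc form a compact subset of $X_{k-1}$. Lemma \ref{lem:model} therefore applies to every $G_{k,i}$, whatever its type, and gives $G_{k,i}\subset\Oka(Y)$. By \eqref{eq:pc}, the set $\Oka(Y)\cap X_k$ is locally pseudoconvex in $X_k$. It contains the tubes $T_{k,i}$, so it contains $C_k\cap X_k$ by \eqref{eq:stage}. It also contains $X_{k-1}$, and Proposition \ref{prop:handle}(4) shows that it equals $X_k$.

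Thus $Y=\Oka(Y)$ is Oka. This proves (1).

\medskip\noindent{\it Step 5: the deformation.}
Let $i_s:X\to Z$ and $j_s:X\to Y$ be isotopies of open embeddings, starting at the holomorphic inclusions and ending at diffeomorphisms. Write $J_Z$ and $J_Y$ for the two complex structures. The paths $i_s^*J_Z$ and $j_s^*J_Y$ consist of integrable structures on $X$ and have the same initial point. Together they give a smooth path from $i_1^*J_Z$ to the Oka structure $j_1^*J_Y$. Transporting it to $Z$ by $i_1$ proves (2).
\end{proof}

\begin{remark}
Concavity outside finitely many balls can be maintained because $\partial D_k$ has dimension three. The complement of the balls is then a neighborhood of a two-dimensional spine, and Lemma \ref{lem:convexify} applies to its cells. The proof uses this feature of surfaces at every handle attachment.
\end{remark}

\section{Smooth four-manifolds}\label{sec:smooth}

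Two classical facts are needed. Every oriented smooth $4$-manifold, compact or not, has a $\mathrm{spin}^c$ structure \cite[Section 5.7]{GS}. Every almost complex structure on an open $4$-manifold is homotopic to an integrable one. The latter belongs to the work of Gromov, Landweber and Adachi on open manifolds; see \cite{Gro86,Lan,Ada}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Given an almost complex structure on $Z$, deform it to an integrable one and apply Theorem \ref{thm:A}(2). This proves (2).

A complex manifold is orientable. Conversely, suppose that $Z$ is oriented. It has the homotopy type of a complex of dimension at most three. The only obstruction to a section of the bundle of compatible almost complex structures, whose fiber is $SO(4)/U(2)\simeq S^2$, is therefore the integral Stiefel--Whitney class $W_3(Z)$. This class vanishes because $Z$ is $\mathrm{spin}^c$. So $Z$ is almost complex, and (1) follows from (2).
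\end{proof}

\begin{remark}
Covering spaces of Oka manifolds are Oka. Hence a free, properly discontinuous, orientation preserving smooth action on a connected oriented $4$-manifold preserves an Oka structure whenever the quotient is noncompact. For example, apply Theorem \ref{thm:B} to $M\times\RR$, where $M$ is a closed orientable hyperbolic $3$-manifold. It gives an Oka structure on the standard smooth $\RR^4$ on which $\pi_1(M)$ acts freely and properly by biholomorphisms.
\end{remark}

\end{document}
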